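\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\avg}[1]{\bigl\langle #1 \bigr\rangle}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\te}{\widetilde{\mathbb{E}}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}
\title{The frozen phase of the Ising perceptron and Stein's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krauth and M\'ezard predicted in 1989 that an Ising perceptron loaded beyond its capacity freezes completely at a positive temperature. We prove this for Gaussian patterns and every margin: the entropy of the Gibbs measure is extensive above a freezing temperature, and below it the entropy stays bounded as the dimension grows. We also show that at every density and every temperature, a typical configuration lies at the bottom of an energy well of linear width and depth. Isolation was previously known for configurations that make no errors. The proofs rest on a correlation inequality for the local fields, which needs no high temperature assumption.
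\end{abstract}

\maketitle

\section{Introduction and results}\label{intro}
\subsection{The Ising perceptron}
Fix a `margin' $\kappa\in\rr$, and let $g_1,g_2,\ldots$ be independent standard Gaussian vectors in $\rr^N$, called `patterns'. For a configuration $\sigma\in\Sigma_N=\{-1,1\}^N$, the `local field' of pattern $a$ is
\[
\ell_a(\sigma):=\frac{1}{\sqrt N}\sum_{i=1}^N g_{ai}\sigma_i .
\]
We say that $\sigma$ violates pattern $a$ if $\ell_a(\sigma)<\kappa$, and satisfies it otherwise. A violation has probability $p:=\Phi(\kappa)$. Throughout, $\gamma$ is the standard Gaussian measure on $\rr$, with density $\phi$ and distribution function $\Phi$. The energy of Gardner and Derrida \cite{gd88} and its minimum are
\[
H(\sigma)=H_M(\sigma):=\sum_{a=1}^M\ind{\ell_a(\sigma)<\kappa},\qquad H^*=H^*_M:=\min_\sigma H_M(\sigma).
\]
Unless stated otherwise, $M=\lfloor\alpha N\rfloor$ for a fixed `density' $\alpha>0$. The Gibbs measure at inverse temperature $\beta>0$ and its entropy are
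\[
G(\sigma):=Z(\beta)^{-1}e^{-\beta H(\sigma)},\qquad S(\beta):=-\sum_\sigma G(\sigma)\log G(\sigma).
\]
For $\beta=\infty$, $G$ is uniform on the minimizers of $H$. We write $\langle\cdot\rangle$ for the average over independent samples $\sigma=\sigma^1,\sigma^2,\ldots$ from $G$. The Hamming distance is $d$, the overlap is $R(\sigma,\tau)=1-2d(\sigma,\tau)/N$, and $R_{12}=R(\sigma^1,\sigma^2)$.

The `capacity' of the model is
\[
\alpha_c=\alpha_c(\kappa):=\inf\bigl\{\alpha>0:\ \pp(H^*_{\lfloor\alpha N\rfloor}=0)\ra0\bigr\},
\]
a positive and finite number. Krauth and M\'ezard \cite{km89} predicted that $\alpha_c(0)\approx0.833$. Ding and Sun \cite{ds19} and Huang \cite{huang24} proved the two matching bounds under numerical conditions, whose verification is given by Shmalo \cite{shmalo26}. Sharpness of the threshold is due to Xu \cite{xu21} and Nakajima and Sun \cite{ns23}. The free energy was computed at small densities by Talagrand \cite{talagrand00, talagrand11} and by Bolthausen, Nakajima, Sun and Xu \cite{bnsx22}, and a variational formula at all densities and positive temperatures appears in the recent preprint \cite{openai26}. Our proofs use neither the value of $\alpha_c$ nor a formula for the free energy.

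\subsection{The frozen phase}
The number $0.833$ is one point of a phase diagram proposed in \cite{km89}. According to that diagram, for each $\alpha>\alpha_c$ the entropy runs out at a strictly positive temperature. On further cooling the free energy no longer changes, and the Gibbs measure is carried by a few single configurations. The freezing temperature goes to zero as $\alpha$ decreases to $\alpha_c$.

This is how Derrida's random energy model \cite{derrida81} behaves, but there the energies are independent. It does not happen in the Sherrington--Kirkpatrick (SK) model, where a typical spin can be flipped at bounded cost. We are not aware of an earlier proof that the perceptron has a frozen phase at any density. Our main result gives one at all densities where it was predicted.

\begin{thm}\label{frozen}
For every $\kappa\in\rr$ and $\alpha>0$ there is $\beta_f=\beta_f(\alpha,\kappa)\in(0,\infty]$ with the following properties.
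\begin{enumerate}
\item[(i)] If $\beta<\beta_f$, then $\limsup_{N\ra\infty}N^{-1}\ee S(\beta)>0$.
\item[(ii)] If $\beta_f<\beta\le\infty$, then $\sup_N\ee S(\beta)<\infty$.
\item[(iii)] $\beta_f$ is finite if and only if $\alpha>\alpha_c$. For $\alpha_c<\alpha\le\alpha_c+1$,
\[
\log\frac{p\alpha}{\alpha-\alpha_c}\le\beta_f\le C(\kappa)\log\frac{2}{\alpha-\alpha_c}.
\]
\end{enumerate}
\end{thm}

\noindent The entropy in (ii) is not divided by $N$. In particular, $\ee\log Z(\beta)=-\beta\,\ee H^*+O(1)$ for finite $\beta>\beta_f$.

By \cite{openai26}, the limit $F(\beta)=\lim N^{-1}\ee\log Z(\beta)$ exists for every finite $\beta$, and hence so does $e_0=\lim N^{-1}\ee H^*$. Given this, the definition \eqref{bfdef} below shows that $F(\beta)>-\beta e_0$ for $\beta<\beta_f$, with equality from $\beta_f$ on. Thus the $\limsup$ in (i) can be replaced by a $\liminf$, and for $\alpha>\alpha_c$ the function $F$ is not analytic at $\beta_f$.

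Krauth and M\'ezard also predicted the value of $\beta_f$, as the zero of the replica symmetric entropy. We do not prove that formula.

\subsection{Energy wells at every temperature}
Theorem \ref{frozen} depends on a geometric property of the Gibbs measure. Call $\sigma$ a {\it $\delta$-well} if
\[
H(\tau)\ge H(\sigma)+\delta\sqrt{N\,d(\sigma,\tau)}\quad\text{whenever } d(\sigma,\tau)\le\delta N .
\]
Distinct $\delta$-wells are more than $\delta N$ apart, since otherwise each would have a larger energy than the other.

\begin{thm}\label{wells}
Fix $\kappa\in\rr$, $0<\alpha_1\le\alpha_2$ and $\beta_0>0$. There are $\delta\in(0,1)$ and $c,C>0$ such that for all $\alpha_1N\le M\le\alpha_2N$ and all $\beta\in[\beta_0,\infty]$,
\[
\ee\, G\{\sigma:\ \sigma\text{ is not a $\delta$-well}\}\le Ce^{-c\sqrt N}.
\]
\end{thm}

The closest earlier results concern `solutions', that is, configurations with $H=0$. Sharpening \cite{km89}, Huang, Wong and Kabashima \cite{hwk13} and Huang and Kabashima \cite{hk14} predicted that a typical solution is at linear distance from all the others. For the symmetric perceptron this was shown by Perkins and Xu \cite{px21} and by Abbe, Li and Sly \cite{als21}. Gong and Li \cite{gl26} have recently proved it for a general class of perceptrons, including ours, and for general disorder. Taking $\beta=\infty$ below capacity in Theorem \ref{wells} gives back the Gaussian half-space case of their theorem.

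What is new in Theorem \ref{wells} is that $\beta$ may be finite and $\alpha$ may exceed $\alpha_c$. Freezing of this kind at all $\alpha$ and $\beta$ is predicted by the replica computation of Malatesta, Passalacqua and Zecchina \cite{mpz26}; see also Horner \cite{horner92}. The difficulty is that once $H(\sigma)>0$, flipping spins repairs errors as well as creating them, and for a fixed $\sigma$ the two effects cancel exactly in the mean. For Theorem \ref{frozen} it is also essential that $\delta$ does not shrink as $\beta\ra\infty$.

\subsection{An explanation of the square root}
Here is the heuristic behind Theorem \ref{wells}. Flipping $k$ spins moves each local field by a symmetric amount of order $\sqrt{k/N}$. So about $\sqrt{kN}$ fields cross $\kappa$ in each direction, in numbers proportional to the density of fields just above and just below $\kappa$. If this density jumps upward at $\kappa$, the energy rises by a multiple of $\sqrt{kN}$. For small $k/N$ this is much larger than $\log\binom Nk$, so no choice of the $k$ spins should escape. We therefore need to find a jump in the law of the local fields under the Gibbs measure.

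\subsection{Stein's method for the local fields}
Local fields are also studied in Chatterjee's work on the SK model \cite{chatterjee10}. His idea is that Gaussian integration by parts in the disorder turns a Gibbs average into a characterizing equation, in the sense of Stein \cite{stein72}, for the law of a local field. The leftover terms involve the overlap, and he controls them by its concentration at high temperature.

For comparison, consider a perceptron with Gibbs weights $\exp\sum_aU(\ell_a(\sigma))$, where $U$ is smooth. Integration by parts in $g_a$ gives
\begin{equation}\label{steinid}
\ee\avg{f'(\ell_a)-\bigl(\ell_a-U'(\ell_a)\bigr)f(\ell_a)}=\ee\avg{R_{12}\,f(\ell_a(\sigma^1))\,U'(\ell_a(\sigma^2))}.
\end{equation}
On the left is the Stein operator of the density proportional to $e^U\phi$. In our model $U(x)=-\beta\ind{x<\kappa}$, so this density is a mixture of two truncated Gaussians and jumps by the factor $e^\beta$.

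The right side does not vanish, and by Corollary \ref{rsb} below the overlap need not concentrate. We make two other observations about it. First, if $f\ge0$ and $U$ is increasing, then pairs with $R_{12}\ge0$ contribute with a known sign. A similar sign condition appears in the proof of Theorem \ref{wells}. Second, if $R_{12}$ stays away from $\pm1$, then $\ell_a(\sigma^2)$ retains some Gaussian noise given $\ell_a(\sigma^1)$. This smooths out $U'$, so the right side cannot alter the size of the jump. Similar smoothing appears in the proof of Theorem \ref{frozen}.

\subsection{The comparison lemma}
Our proof of the comparison lemma uses nonnegative solutions of Stein's equation. Call a bounded function $v$ {\it admissible at $s$} if it is nondecreasing on each of $(-\infty,s)$ and $[s,\infty)$, and its $\gamma$-average over $[s,\infty)$ is at most its $\gamma$-average over $(-\infty,s)$. The next lemma is proved at the end of the paper.

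\begin{lmm}\label{steinlmm}
If $v$ is admissible at $s$, then the equation
\[
f'(x)-xf(x)=\int v\,d\gamma-v(x),\qquad f(s)=0,
\]
has a locally absolutely continuous solution $f\ge0$, and $f\phi$ has the same finite limit at $+\infty$ and $-\infty$.
\end{lmm}

We dispose of negative overlaps by deleting them from the partition function. For finite $\beta$ and a nonempty set $J\subseteq\{1,\ldots,N\}$, write $\tau\sim\sigma$ if $\sum_{i\in J}\sigma_i\tau_i\ge0$, and put
\[
W(\sigma):=\biggl(\sum_{\tau\sim\sigma}e^{-\beta(H(\tau)-H(\sigma))}\biggr)^{-1}.
\]
For fixed $\sigma$, let $\xi_a=|J|^{-1/2}\sum_{i\in J}g_{ai}\sigma_i$. Let $\mf$ be generated by the components of $g_1,\ldots,g_M$ orthogonal to the vector $(\sigma_i\ind{i\in J})_{i\le N}$. Given $\mf$, the $\xi_a$ are independent standard Gaussians, and there are $\mf$-measurable numbers $s_a$ such that $\sigma$ violates pattern $a$ exactly when $\xi_a<s_a$. When $J$ is the full set, $\xi_a=\ell_a(\sigma)$ and $s_a=\kappa$.

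\begin{lmm}\label{compare}
We have $G(\sigma)\le W(\sigma)\le1$ and $\sum_\sigma W(\sigma)\le|J|+1$. Moreover, fix $\sigma$, and for each $a$ let $v_a\ge0$ be an $\mf$-measurable random function that is admissible at $s_a$. Then
\[
\ee\biggl(W(\sigma)\prod_{a=1}^Mv_a(\xi_a)\,\biggl|\,\mf\biggr)\le\ee\bigl(W(\sigma)\,|\,\mf\bigr)\prod_{a=1}^M\int v_a\,d\gamma .
\]
\end{lmm}
\begin{proof}
The bounds $G\le W\le1$ are clear. Given the patterns, attach to each $\sigma$ an independent exponential clock of rate $e^{-\beta H(\sigma)}$. Then $W(\sigma)$ is the probability that $\sigma$ rings first among $\{\tau:\tau\sim\sigma\}$. Suppose $n$ configurations have this property. Their restrictions to $J$ have pairwise inner products at most $-1$, so the squared length of the sum of these restrictions is at most $n|J|-n(n-1)$. Hence $n\le|J|+1$, and averaging over the clocks bounds $\sum_\sigma W(\sigma)$.

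Now fix $\sigma$ and $a$, condition on $\mf$ and on all $\xi_b$ with $b\ne a$, and write $W(\sigma)=w(\xi_a)$. If $\tau\sim\sigma$, then $\ell_a(\tau)$ is nondecreasing in $\xi_a$. So the contribution
\[
\ind{\ell_a(\tau)<\kappa}-\ind{\xi_a<s_a}
\]
of pattern $a$ to $H(\tau)-H(\sigma)$ is nonincreasing on each side of $s_a$. It is nonpositive on the left and nonnegative on the right. Since $W(\sigma)$ is increasing in all these contributions, $w$ is nonincreasing on each side of $s_a$, and $w(+\infty)\ge w(-\infty)$.

Let $f$ be the function that Lemma \ref{steinlmm} gives for $v_a$, and let $L\ge0$ be the limit of $f\phi$. Since $(f'-xf)\phi=(f\phi)'$, integration by parts gives
\[
\int\bigl(f'(x)-xf(x)\bigr)w(x)\,d\gamma(x)=L\bigl(w(+\infty)-w(-\infty)\bigr)-\int f\phi\,dw\ \ge\ 0 .
\]
Here we used that $dw$ is a negative measure away from $s_a$, and that $f(s_a)=0$. By Stein's equation, this says $\int v_aw\,d\gamma\le\int v_a\,d\gamma\int w\,d\gamma$. The other factors are nonnegative, so we may replace $v_a(\xi_a)$ by $\int v_a\,d\gamma$ for $a=1,\ldots,M$ in turn.
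\end{proof}

\noindent The clock argument is the usual proof of the weighted Caro--Wei bound (see \cite{as16} for the unweighted case), and the second assertion is a correlation inequality in the spirit of Harris \cite{harris60}. In \cite{chatterjee10}, statements about a typical disorder come from a second moment identity. We need exponentially small probabilities, and get them by applying Stein's inequality to all the patterns in succession.

\subsection{Other results}
We record three consequences of the two theorems.

\subsubsection{Low-lying configurations and the overlap}
Let $\mn(r)$ be the number of $\sigma$ with $H(\sigma)\le H^*+r$. Above capacity, $\mn(0)$ is bounded in probability and $\mn(r)$ grows exponentially in $r$. Replica symmetry is broken in the frozen phase, and the pure states are single configurations.

\begin{cor}\label{rsb}
Let $\alpha>\alpha_c$ and $\beta_f<\beta<\infty$. There are $\delta,c,C>0$ such that for all large $N$ and all integers $0\le r\le N$,
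\[
cr-C\le\ee\log\mn(r)\le\beta r+C,
\]
and
\[
\ee\avg{\ind{R_{12}=1}}\ge c,\quad\ee\avg{\ind{R_{12}<1-2\delta}}\ge c,\quad\ee\avg{\ind{1-2\delta\le R_{12}<1}}\le Ce^{-c\sqrt N}.
\]
With probability tending to one, every minimizer of $H$ is a $\delta$-well.
\end{cor}

\noindent We do not know whether the overlap of two distinct samples concentrates at one value.

\subsubsection{Dynamics}
Local dynamics is slow at every temperature, however high.

\begin{cor}\label{slow}
For all $\alpha,\beta\in(0,\infty)$ there is $c>0$ such that the following holds with probability tending to one. Every Markov chain on $\Sigma_N$ that preserves $G$ and changes at most $cN$ spins per step has mixing time at least $e^{cN}$.
\end{cor}

\subsubsection{Binary patterns}
The patterns in \cite{km89} are uniform on $\{-1,1\}^N$. For these we obtain the transition on the scale $N$, though not the $O(1)$ bound.

\begin{cor}\label{binary}
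Let the patterns be independent and uniform on $\{-1,1\}^N$, and let $\beta_f$ be the constant of Theorem \ref{frozen}. Then $\ee S(\beta)=o(N)$ for $\beta>\beta_f$, and $\limsup N^{-1}\ee S(\beta)>0$ for $\beta<\beta_f$.
\end{cor}

Section \ref{outlines} describes the two main arguments informally, and Section \ref{proofs} gives them in full.

\section{Proof outlines}\label{outlines}
\noindent{\it Sketch of the proof of Theorem \ref{wells}.}
A sample from $G$ has $H(\sigma)\le(p-\eta)M$ for some $\eta>0$. We want to convert this excess of satisfied patterns into an excess near $\kappa$. Let $\sigma^A$ be $\sigma$ with a set $A$ of $k$ spins flipped, and let $b$ be a small multiple of $\sqrt{k/N}$. We apply Lemma \ref{compare}, with $J=A^c$, to a negative exponential moment of a slightly truncated version of
\[
H(\sigma^A)-H(\sigma)+bH(\sigma).
\]
It shows that under $G$ this quantity is rarely much smaller than $bpM$, which is its mean for a fixed $\sigma$. Therefore $H(\sigma^A)-H(\sigma)$ is at least a multiple of $b\eta M$. The failure probability is about $Ne^{-c\sqrt{kN}}$, which can be summed over~$A$.

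\vskip.1in
\noindent{\it Sketch of the proof of Theorem \ref{frozen}.}
Suppose that $G$ has no large atom. By Theorem \ref{wells}, independent samples are then far apart. This has two consequences.

First, a fresh pattern is unlikely to be violated by almost all of the mass of $G$. Quantitatively, this gives $\ee\langle H\rangle\le Ce^{-c\beta}N$. Above capacity $H^*$ is of order $N$, so $\beta$ cannot be large.

Second, the density of the local fields jumps at $\kappa$ by exactly $e^\beta$. Perturb a small random fraction of the patterns. This erodes the jump and raises the energy of $\sigma$, say by $\Delta$. For a given configuration, the chance that undoing the perturbation restores the jump is about $e^{-\beta\Delta}$. So the perturbed system, which has the same law as the original, must contain about $e^{\beta\Delta}$ configurations at that energy. Since $\Delta$ is of order $N$, the entropy is extensive at every $\beta'<\beta$. Hence $G$ must have large atoms whenever $\beta>\beta_f$. This use of invariance under a random evolution is related to the quasi-stationarity of Ruzmaikina and Aizenman \cite{ra05}.

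\section{Complete proofs}\label{proofs}
\subsection{Some estimates}
Below, $c$ and $C$ are positive constants that may depend on $\kappa$ and on the fixed parameters of the statement being proved, but not on $N$. We always take $N$ large. We use Hoeffding's inequality, including its version for sampling without replacement \cite{hoeffding63}, as well as the bounded differences inequality, Gaussian concentration and Sudakov's minoration \cite{blm13}.

For finite $\beta$, define
\[
\Lambda(\beta):=\log Z(\beta)+\beta H^*=-\log\max_\sigma G(\sigma).
\]
This is nonincreasing in $\beta$ and lies in $[0,N\log2]$. Removing one pattern changes $H^*$ by at most $1$, and changes $\log Z(\beta)$ and $\Lambda(\beta)$ by at most $\beta$. For $0<\beta'<\beta$, Jensen's inequality gives $\Lambda(\beta')-\Lambda(\beta)\ge(\beta-\beta')\langle H-H^*\rangle$, where the average is taken at $\beta$. Hence
\begin{equation}\label{ent}
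\Lambda(\beta)+\beta\avg{H-H^*}=S(\beta)\le\frac{\beta}{\beta-\beta'}\,\Lambda(\beta').
\end{equation}

\begin{lmm}\label{below}
In the setting of Theorem \ref{wells}, there is $\eta\in(0,1)$ such that, uniformly in $M$ and $\beta$,
\[
\ee\,G\{H>(p-\eta)M\}\le Ce^{-cN}.
\]
\end{lmm}
\begin{proof}
The Gibbs probability in question is nonincreasing in $\beta$. So it is enough to treat $\beta=\min\{\beta_0,1,1/(16\alpha_2)\}$. For $m<M$, let $G_m$ and $Z_m$ refer to the first $m$ patterns, and put $Q=G_m\{\ell_{m+1}<\kappa\}$. Then $\ee Q=p$.

Since $G_m(\sigma)\le e^{\beta M}2^{-N}$, Hoeffding's inequality gives
\[
G_m^{\otimes2}\{R_{12}>1/2\}\le e^{\beta M-N/8}\le1/2 .
\]
For standard Gaussians $X,Y$ with correlation in $[-1,1/2]$, the probability of $\{X<\kappa\le Y\}$ is bounded below by a positive constant. Therefore $\ee\,Q(1-Q)\ge c$. Taylor's formula in $\beta$ gives
\[
\log\frac{Z_{m+1}}{Z_m}=\log(1-Q+Qe^{-\beta})\ge-\beta Q+\frac{\beta^2}{2e}Q(1-Q).
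\]
Summing over $m$, we get $\ee\log Z\ge N\log2-\beta(p-3\eta)M$ for some $\eta\in(0,1)$. By bounded differences, $\log Z\ge N\log2-\beta(p-2\eta)M$ with probability at least $1-e^{-cN}$. On this event, $G\{H>(p-\eta)M\}\le e^{-\beta\eta M}$.
\end{proof}

The next two lemmas adapt Talagrand's method of adding one pattern at a time \cite{talagrand11}; see also \cite{xu21,ns23}. We give proofs because we need to follow the constants.

\begin{lmm}\label{add}
There are a universal $c_0\in(0,1/2]$ and constants $C_0,C_1\ge1$ depending only on $\kappa$ with the following property. Let $0<\delta\le1$ and $\theta=c_0\delta$. Let $F\subseteq\Sigma_N$ be a fixed nonempty set whose points are at least $\delta N$ apart. Then
\begin{gather}
\pp(\text{every $\sigma\in F$ violates pattern }1)\le C_0|F|^{-2\theta},\label{addone}\\
\pp(\text{no $\sigma\in F$ satisfies all of the patterns }1,\ldots,n)\le C_1^n|F|^{-\theta}.\label{addmany}
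\end{gather}
\end{lmm}
\begin{proof}
Distinct points of $F$ have $\ee(\ell_1(\sigma)-\ell_1(\tau))^2\ge4\delta$. By Sudakov's minoration, $m:=\ee\max_F\ell_1$ is at least $(8c_0\delta\log|F|)^{1/2}$ for a universal $c_0\le1/2$. Gaussian concentration bounds the probability in \eqref{addone} by $e^{-(m-\kappa)_+^2/2}\le e^{\kappa^2/2-m^2/4}$. This proves \eqref{addone}.

Let $F_j$ be the set of points of $F$ that satisfy the first $j$ patterns, and let $T=(|F|+1)/(|F_1|+1)$. For an integer $1\le L\le|F|$, choose at least $|F|/(2L)$ disjoint subsets of $F$ of size $L$. By \eqref{addone} and Markov's inequality, at least half of them meet $F_1$, except with probability $2C_0L^{-2\theta}$. So $\pp(T>4L)\le2C_0L^{-2\theta}$, and this also holds trivially for $L>|F|$. It follows that $\pp(T>t)\le16C_0t^{-2\theta}$ for all $t\ge1$, and hence $\ee T^\theta\le C_1:=1+16C_0$.

Applying this conditionally to $F_1,F_2,\ldots$ gives $\ee(|F_n|+1)^{-\theta}\le C_1^n(|F|+1)^{-\theta}$, which implies \eqref{addmany}.
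\end{proof}

\noindent The cube contains exponentially many points at mutual distance at least $N/4$, so \eqref{addmany} confirms that $\alpha_c>0$. A first moment bound gives $\alpha_c<\infty$.

\begin{lmm}\label{extensive}
If $\alpha>\alpha_c$ and $t=\min\{\alpha-\alpha_c,1\}$, then
\[
\liminf_{N\ra\infty} N^{-1}\ee H^*\ge c(\kappa)\,t^4 .
\]
\end{lmm}
\begin{proof}
Put $M_0=\lfloor(\alpha_c+t/2)N\rfloor$, $s=p^2t/15$, $\delta=s^2/4$ and $\theta=c_0\delta$. A Hamming ball of radius $\delta N$ has at most $(e/\delta)^{\delta N}\le e^{2\sqrt\delta N}=e^{sN}$ points.

Let $n=\lfloor\varepsilon N\rfloor$ with $\varepsilon=c(\kappa)t^4$. The logarithm of $C_1^n\binom{M_0}{n}$ is at most $C(\kappa)\varepsilon^{3/4}N$, while $\theta s$ is a constant multiple of $t^3$. So if $c(\kappa)$ is small, then
\[
C_1^n\binom{M_0}{n}\le e^{\theta sN/2}\qquad\text{and}\qquad n\le\frac p2(M-M_0).
\]
Let $\mathcal A=\{\sigma:H_{M_0}(\sigma)\le n\}$. For $B\subseteq\{1,\ldots,M_0\}$ of size $n$, let $\mathcal A_B$ be the set of configurations that satisfy every pattern $a\le M_0$ outside $B$. These sets cover $\mathcal A$. So if $|\mathcal A|>e^{3sN}$, then some $\mathcal A_B$ has at least $e^{2sN}$ points, and contains at least $e^{sN}$ points that are $\delta N$ apart. If also $H^*_{M_0}>0$, none of these points satisfies all the patterns in $B$. Those patterns are independent of $\mathcal A_B$, so \eqref{addmany} gives
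\[
\pp\bigl(|\mathcal A|>e^{3sN}\bigr)\le\pp(H^*_{M_0}=0)+\binom{M_0}{n}C_1^ne^{-\theta sN}\ra0 .
\]
A given $\sigma$ violates at most $n$ of the last $M-M_0$ patterns with probability at most $e^{-p^2(M-M_0)/2}\le Ce^{-p^2tN/4}$. Since $3s<p^2t/4$, a union bound over $\mathcal A$ shows that $\pp(H^*_M\le n)\ra0$.
\end{proof}

\begin{lmm}\label{many}
For every $\alpha>0$ and all integers $1\le r\le N$, we have
\[
\pp(\log\mn(r)\le cr)\le Ce^{-cr}.
\]
\end{lmm}
\begin{proof}
Let $\hat\sigma$ be the lexicographically first minimizer of $H_{M+r}$, and let $Y$ be the number of patterns among the last $r$ that it violates. Permuting the patterns does not change $\hat\sigma$. So given $H^*_{M+r}$, the variable $Y$ is hypergeometric with mean $rH^*_{M+r}/(M+r)$. By Lemma \ref{below} and Hoeffding's inequality,
\[
\pp\bigl(Y>(p-\eta/2)r\bigr)\le e^{-\eta^2r/2}+Ce^{-cN}.
\]
On the other hand $H_M(\hat\sigma)\le H^*_{M+r}\le H^*_M+r$, so $\hat\sigma$ is one of the configurations counted by $\mn(r)$. These are determined by the first $M$ patterns. A union bound over them gives
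\[
\pp\bigl(Y\le(p-\eta/2)r,\ \mn(r)\le e^{\eta^2r/4}\bigr)\le e^{\eta^2r/4}e^{-\eta^2r/2}.
\]
Adding the two bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{wells}}
We may assume that $\beta$ is finite. The constants will not depend on $\beta$, so the case $\beta=\infty$ follows by taking a limit with $N$ fixed. Let $\eta$ be as in Lemma \ref{below}.

Fix a set $A$ of $k$ sites, where $1\le k\le N/4$. Put
\[
\varepsilon=\sqrt{k/N},\qquad\phi_0=\phi(2|\kappa|+1),\qquad b=\frac{\phi_0\eta\varepsilon}{8},\qquad\lambda=\frac{\phi_0\eta^2}{128}.
\]
Fix $\sigma$, let $\sigma^A$ be obtained by flipping the spins in $A$, and use the notation of Lemma \ref{compare} with $J=A^c$. The variables $y_a=k^{-1/2}\sum_{i\in A}g_{ai}\sigma_i$ are independent standard Gaussians and are $\mf$-measurable. We have
\[
\ell_a(\sigma)=\sqrt{1-\varepsilon^2}\,\xi_a+\varepsilon y_a,\qquad\ell_a(\sigma^A)=\sqrt{1-\varepsilon^2}\,\xi_a-\varepsilon y_a .
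\]
Thus $\sigma$ violates pattern $a$ when $\xi_a<s_a$, and $\sigma^A$ violates it when $\xi_a<s_a'$, where
\[
s_a=\frac{\kappa-\varepsilon y_a}{\sqrt{1-\varepsilon^2}},\qquad s_a'=\frac{\kappa+\varepsilon y_a}{\sqrt{1-\varepsilon^2}}.
\]
Let $\Delta_a=\Phi(s_a')-\Phi(s_a)$. Then $\ee\Phi(s_a)=p$ and $\ee\Delta_a=0$. Since $\varepsilon\le1/2$,
\begin{equation}\label{delta}
2\phi_0\varepsilon\min\{|y_a|,1\}\le|\Delta_a|\le\varepsilon|y_a| .
\end{equation}
For the lower bound, note that $|\Delta_a|$ increases with $|y_a|$, and that $|s_a|$ and $|s_a'|$ are at most $2|\kappa|+1$ when $|y_a|\le1$.

Now set $b_a=\min\{b,|\Delta_a|/2\}$ and
\[
u_a(x)=\ind{x<s_a'}-(1-b_a)\ind{x<s_a},\qquad v_a(x)=e^{-\lambda u_a(x)} .
\]
We claim that $v_a$ is admissible at $s_a$. It is clearly nondecreasing on each side of $s_a$. If $\Delta_a\ge0$, its average on the left is $e^{-\lambda b_a}\ge1-\lambda\Delta_a/2$, and its average on the right is at most $1-(1-e^{-\lambda})\Delta_a\le1-\lambda\Delta_a/2$. If $\Delta_a<0$, its average on the right is $1$, and its average on the left is at least $e^{-\lambda|\Delta_a|/2}(1+\lambda|\Delta_a|)\ge1$. This proves the claim.

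Next, $|u_a|\le1$ and $\int u_a^2\,d\gamma\le|\Delta_a|+b_a^2\le2|\Delta_a|$. Using $e^{-x}\le1-x+x^2$ for $|x|\le1$, we obtain
\begin{equation}\label{mgf}
\int v_a\,d\gamma\le e^{-\lambda\zeta_a},\qquad\text{where }\ \zeta_a:=\Delta_a+b_a\Phi(s_a)-2\lambda|\Delta_a| .
\end{equation}
By \eqref{delta}, $\pp(b_a<b)\le\pp(|y_a|<\eta/8)\le\eta/8$ and $2\lambda\ee|\Delta_a|\le2\lambda\varepsilon=b\eta/8$. Therefore $\ee\zeta_a\ge b(p-\eta/4)$. The variables $\zeta_a/\varepsilon$ are i.i.d.\ and bounded in absolute value by $2|y_a|$, and $b/\varepsilon$ is a constant. By the Chernoff bound, the $\mf$-measurable event
\[
E_\sigma:=\biggl\{\sum_{a=1}^M\zeta_a\ge b(p-\eta/2)M\biggr\}
\]
fails with probability at most $e^{-cN}$, where $c$ does not depend on $k$. This event depends on $\sigma$ only through $(\sigma_i)_{i\in A}$. Hence
\begin{equation}\label{good}
\pp(E_\sigma\text{ fails for some }\sigma)\le2^ke^{-cN}.
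\end{equation}

Consider the event
\[
B_\sigma:=\bigl\{H(\sigma)\le(p-\eta)M,\ \ H(\sigma^A)-H(\sigma)\le b\eta M/4\bigr\}.
\]
Since $b_a\le b$, on $B_\sigma$ we have
\[
\sum_{a=1}^Mu_a(\xi_a)\le H(\sigma^A)-H(\sigma)+bH(\sigma)\le b(p-3\eta/4)M .
\]
Lemma \ref{compare} and \eqref{mgf} now give
\begin{align*}
\ee\bigl(G(\sigma)\mathbf 1_{B_\sigma\cap E_\sigma}\bigr)&\le e^{\lambda b(p-3\eta/4)M}\,\ee\biggl(\mathbf 1_{E_\sigma}W(\sigma)\prod_{a=1}^Mv_a(\xi_a)\biggr)\\
&\le e^{-\lambda b\eta M/4}\,\ee W(\sigma).
\end{align*}
Note that $b\eta M/4\ge\delta_0\sqrt{kN}$, where $\delta_0=\phi_0\eta^2\alpha_1/32$. Summing over $\sigma$, and using $\sum_\sigma W(\sigma)\le N$ and \eqref{good}, we get
\begin{equation}\label{oneset}
\ee\sum_\sigma G(\sigma)\mathbf 1_{B_\sigma}\le2^ke^{-cN}+Ne^{-\lambda\delta_0\sqrt{kN}}\le2^{k+1}Ne^{-c_1\sqrt{kN}}
\end{equation}
for a constant $c_1>0$.

Choose $\delta\le\min\{\delta_0,1/4\}$ so small that $\sqrt x\log(2e/x)\le c_1/2$ for $0<x\le\delta$. Then $2^k\binom Nk\le e^{c_1\sqrt{kN}/2}$ for $1\le k\le\delta N$. If $H(\sigma)\le(p-\eta)M$ and $\sigma$ is not a $\delta$-well, then $B_\sigma$ occurs for some $A$ with $1\le|A|\le\delta N$. The sum of \eqref{oneset} over all such $A$ is at most $2N^2e^{-c_1\sqrt N/2}$. Together with Lemma \ref{below}, this proves the theorem.

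\subsection{The jump in the law of the local fields}
In this subsection $\beta$ is finite, $\Lambda=\Lambda(\beta)$, and we assume that
\begin{equation}\label{diverge}
\ee\Lambda\ra\infty\quad\text{along a subsequence of }N .
\end{equation}
All limits are taken along this subsequence. To focus on disorders for which $G$ has no large atom, we bias by $\Lambda$ and define
\[
\te X:=\frac{\ee(\Lambda\langle X\rangle)}{\ee\Lambda}.
\]
The density $\Lambda/\ee\Lambda$ is eventually at most $N$, so exponentially unlikely events remain so. In particular, suppose that $X$ is a function of $M$ independent patterns that changes by $O(1)$ when one pattern is replaced. Then the bounded differences inequality gives
\begin{equation}\label{bias}
\te X=\ee X+o(N).
\end{equation}
Let $\delta$ be a constant for which Theorem \ref{wells} holds at this $\beta$ with $M-1$ patterns. The next lemma makes precise the second observation about \eqref{steinid}.

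\begin{lmm}\label{jump}
Assume \eqref{diverge}. Along a further subsequence, the law of $\ell_M(\sigma)$ under $\te$ converges in total variation to $\psi\,d\gamma$, where
\[
\psi(x)=e^{-\beta\ind{x<\kappa}}D(x)
\]
for a Lipschitz function $D:\rr\ra[1,e^\beta]$. Moreover,
\begin{equation}\label{lowenergy}
\int_{-\infty}^\kappa\psi\,d\gamma\le(4C_0+2)\,e^{-c_0\delta\beta/2}.
\end{equation}
\end{lmm}
\begin{proof}
Let $G_-$, $\langle\cdot\rangle_-$ and $\Lambda_-$ refer to the first $M-1$ patterns, and put $\ee_-X=\ee(\Lambda_-\langle X\rangle_-)/\ee\Lambda_-$. Under $\ee_-$, the pattern $g_M$ is standard Gaussian and independent of $G_-$ and its samples.

The set $\{\tau:|R(\sigma,\tau)|\ge1-\delta\}$ is a union of two balls of radius $\delta N/2$, so it contains at most two $\delta$-wells. Each has mass at most $e^{-\Lambda_-}$. By Theorem \ref{wells},
\begin{equation}\label{apart}
\ee_-\ind{|R_{12}|\ge1-\delta}\le\frac{2\,\ee(\Lambda_-e^{-\Lambda_-})+CNe^{-c\sqrt N}}{\ee\Lambda_-}\ra0 .
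\end{equation}

Let $Q=G_-\{\ell_M<\kappa\}$ and $\Psi(q)=(1-q+qe^{-\beta})^{-1}$. On $[0,1]$, the function $\Psi$ takes values in $[1,e^\beta]$ and is $e^{2\beta}$-Lipschitz. For measurable $u$ with $|u|\le1$,
\begin{equation}\label{lastpattern}
\avg{u(\ell_M)}=\Psi(Q)\avg{u(\ell_M)e^{-\beta\ind{\ell_M<\kappa}}}_- .
\end{equation}
Let $g^\perp$ be the component of $g_M$ orthogonal to $\sigma$. When $\ell_M(\sigma)=x$, the variable $Q$ equals
\[
Q_x:=G_-\bigl\{\tau:\ R(\sigma,\tau)x+N^{-1/2}g^\perp\cdot\tau<\kappa\bigr\}.
\]
Put $D_N(x)=\ee_-\Psi(Q_x)$. Since $|\Lambda-\Lambda_-|\le\beta$, replacing the bias $\Lambda$ by $\Lambda_-$ gives
\[
\biggl|\,\te\,u(\ell_M(\sigma))-\int u(x)e^{-\beta\ind{x<\kappa}}D_N(x)\,d\gamma(x)\biggr|\le\frac{2\beta}{\ee\Lambda}.
\]
For fixed $\sigma$ and $\tau$, the variable $N^{-1/2}g^\perp\cdot\tau$ is Gaussian with variance $1-R(\sigma,\tau)^2$. This is at least $\delta$ when $|R(\sigma,\tau)|<1-\delta$. So by \eqref{apart},
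\[
|D_N(x)-D_N(y)|\le e^{2\beta}\,\ee_-|Q_x-Q_y|\le e^{2\beta}\delta^{-1/2}|x-y|+o(1),
\]
uniformly in $x$ and $y$. Choose a subsequence along which $D_N$ converges at every rational point. It then converges everywhere to a Lipschitz function $D$, and dominated convergence proves the first assertion.

For the second, let $L=\lceil e^{\beta/2}\rceil\ge2$. By considering separately the cases $1-Q\ge1/L$ and $1-Q<1/L$, we see that
\[
\avg{\ind{\ell_M<\kappa}}=Qe^{-\beta}\Psi(Q)\le Le^{-\beta}+4Q^L .
\]
Now $\ee_-Q^L$ is the probability that $L$ samples from $G_-$ all violate pattern $M$. By \eqref{apart}, these samples are at least $\delta N/2$ apart with probability $1-o(1)$. So \eqref{addone} gives $\ee_-Q^L\le C_0L^{-c_0\delta}+o(1)$, and \eqref{lowenergy} follows.
\end{proof}

\begin{lmm}\label{boost}
If \eqref{diverge} holds, then $\limsup N^{-1}\ee\Lambda(\beta')>0$ for every $\beta'\in(0,\beta)$.
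\end{lmm}
\begin{proof}
We work along the subsequence of Lemma \ref{jump}. For a function $\rho$ bounded away from $0$ and $\infty$, let
\[
I(\rho):=\int\rho(x)\bigl(\log\rho(x)+\beta'\ind{x<\kappa}\bigr)\,d\gamma(x).
\]
For an angle $\omega$ and $t\in(0,1)$, define
\[
P\rho(x)=\int\rho(x\cos\omega+z\sin\omega)\,d\gamma(z),\qquad K\rho=(1-t)\rho+tP\rho .
\]
These are self-adjoint Markov operators on $L^2(\gamma)$.

We first show that $\omega$ and $t$ can be chosen so that
\begin{equation}\label{drop}
I(K\psi)<I(\psi).
\end{equation}
Let $h(x)=\log\psi(x)+\beta'\ind{x<\kappa}$, and let $X,Y$ be standard Gaussians with correlation $\cos\omega$. The derivative of $I(K\psi)$ at $t=0$ is
\[
\int(P\psi-\psi)h\,d\gamma=-\frac12\,\ee\bigl[(\psi(X)-\psi(Y))(h(X)-h(Y))\bigr].
\]
The product in brackets is bounded, and it is nonnegative when $X$ and $Y$ lie on the same side of $\kappa$. For small $\omega$ they lie on opposite sides with probability at least $c\omega$, by \eqref{delta} with $\varepsilon=\sin(\omega/2)$. Also $\ee(X-Y)^2\le\omega^2$. So conditionally on lying on opposite sides, both variables tend to $\kappa$ in probability as $\omega\ra0$. Since $D$ is continuous, the product then tends to
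\[
D(\kappa)(1-e^{-\beta})(\beta-\beta')>0 .
\]
Thus the derivative is negative for small $\omega$, which gives \eqref{drop} for small $t$. Fix such $\omega$ and $t$.

Now perturb the patterns. Independently for each $a$, let $g_a'=g_a$ with probability $1-t$. Otherwise let $g_a'=g_a\cos\omega+\hat g_a\sin\omega$, where $\hat g_a$ is a fresh pattern. The pairs $(g_a,g_a')$ are independent, and each is exchangeable. Let $\ell_a'$, $H'$ and $Z'$ be defined from the new patterns. For each fixed $\tau$, exchangeability gives $\ee(\psi(\ell_a(\tau))\,|\,g')=K\psi(\ell_a'(\tau))$. Therefore
\[
T:=\sum_\tau\frac{e^{-\beta'H'(\tau)}}{Z'(\beta')}\prod_{a=1}^M\frac{\psi(\ell_a(\tau))}{K\psi(\ell_a'(\tau))}
\]
has mean one. By Jensen's inequality, $\te\log T\le\log\te T\le\log N$.

Bound $T$ from below by its term $\tau=\sigma$, where $\sigma$ is sampled from the original Gibbs measure at $\beta$, independently of the perturbation. Writing $h_1(x)=\log K\psi(x)+\beta'\ind{x<\kappa}$, we get
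\begin{equation}\label{balance}
\te\sum_{a=1}^M\bigl(h(\ell_a(\sigma))-h_1(\ell_a'(\sigma))\bigr)\le\te\bigl(\beta'H(\sigma)+\log Z'(\beta')\bigr)+\log N .
\end{equation}
By symmetry, the $M$ terms on the left have the same expectation. Given $\sigma$ and the original patterns, $\ell_M'(\sigma)$ is obtained from $\ell_M(\sigma)$ by one step of $K$. So by Lemma \ref{jump} its law tends to $(K\psi)\,d\gamma$ in total variation. Since $h$ and $h_1$ are bounded, the left side of \eqref{balance} equals $M(I(\psi)-I(K\psi))+o(N)$.

For the right side, \eqref{ent} gives $\langle H\rangle\le H^*+\Lambda(\beta')/(\beta-\beta')$. Apply \eqref{bias} to $H^*$, $\Lambda(\beta')$ and $\log Z'(\beta')$, and note that $\ee\log Z'(\beta')=\ee\Lambda(\beta')-\beta'\ee H^*$. This yields
\[
M\bigl(I(\psi)-I(K\psi)\bigr)\le\frac{\beta}{\beta-\beta'}\,\ee\Lambda(\beta')+o(N).
\]
By \eqref{drop}, the lemma follows.
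\end{proof}

\subsection{Proof of Theorem \ref{frozen}}
Define
\begin{equation}\label{bfdef}
\beta_f:=\inf\{\beta\in(0,\infty):\ \ee\Lambda(\beta)=o(N)\},
\end{equation}
with $\inf\emptyset=\infty$. Since $\Lambda(\beta)\ge N\log2-\beta M$, we have $\beta_f>0$. Part (i) holds because $S\ge\Lambda$.

Let $\beta_f<\beta<\infty$, and pick $\beta'\in(\beta_f,\beta)$. Then $\ee\Lambda(\beta')=o(N)$, so Lemma \ref{boost} rules out \eqref{diverge}. In other words,
\begin{equation}\label{bounded}
\sup_N\ee\Lambda(\beta)<\infty\quad\text{for every finite }\beta>\beta_f .
\end{equation}
Applying \eqref{bounded} at $\beta'$ and using \eqref{ent}, we get (ii) for finite $\beta$. For $\beta=\infty$, use $S(\infty)=\log\mn(0)\le\Lambda(\beta')$.

We turn to the upper bound in (iii). Let $\alpha>\alpha_c$. Take $\delta$ from Theorem \ref{wells} with $\beta_0=1$, $\alpha_1=\alpha_c/2$ and $\alpha_2=\max\{\alpha,\alpha_c+1\}$. If $1\le\beta<\beta_f$, then \eqref{diverge} holds. Along the subsequence of Lemma \ref{jump}, \eqref{bias} and symmetry give
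\[
\ee H^*\le\te H(\sigma)+o(N)=M\int_{-\infty}^\kappa\psi\,d\gamma+o(N).
\]
Combining this with Lemma \ref{extensive} and \eqref{lowenergy}, we find
\[
c(\kappa)\min\{\alpha-\alpha_c,1\}^4\le\alpha(4C_0+2)\,e^{-c_0\delta\beta/2}.
\]
Since $\delta$ does not depend on $\beta$, this bounds $\beta$, and so $\beta_f<\infty$. For $\alpha\le\alpha_c+1$ the constant $\delta$ depends only on $\kappa$, and we obtain the stated upper bound.

Finally, let $\alpha>0$ be arbitrary, and suppose that $\beta_f<\beta<\infty$. By \eqref{lastpattern} and $\Psi\ge1$, we have $\ee\langle H\rangle\ge Mpe^{-\beta}$. By (ii) and \eqref{ent}, $\ee\langle H-H^*\rangle$ is bounded. Hence
\[
\liminf_{N\ra\infty}N^{-1}\ee H^*\ge\alpha pe^{-\beta}.
\]
Take $0<\alpha'<\min\{\alpha,\alpha_c\}$ and $M'=\lfloor\alpha'N\rfloor$. Along some subsequence $\pp(H^*_{M'}=0)$ is bounded below, and there $\ee H^*_{M'}=o(N)$ by bounded differences. Since $H^*_M\le H^*_{M'}+M-M'$, the $\liminf$ above is at most $\alpha-\alpha'$. Thus $\alpha pe^{-\beta}\le(\alpha-\alpha_c)_+$. This is impossible when $\alpha\le\alpha_c$, and it gives the lower bound on $\beta_f$ when $\alpha>\alpha_c$.

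\subsection{Proof of Corollary \ref{rsb}}
We have $\log\mn(r)\le\beta r+\Lambda(\beta)$. So the bounds on $\ee\log\mn(r)$ follow from \eqref{bounded} and Lemma \ref{many}.

Take $\delta$ from Theorem \ref{wells} with $\beta_0=\beta$. Distinct $\delta$-wells have overlap less than $1-2\delta$, which gives the third overlap bound. By Lemma \ref{many} and \eqref{bounded}, there are constants $r$ and $C$ such that $\mn(r)\ge2$ and $\Lambda(\beta)\le C$ with probability at least $1/2$. On that event, two distinct configurations each have mass at least $e^{-\beta r-C}$. So both $\{R_{12}=1\}$ and $\{R_{12}<1\}$ have probability bounded below. With the third bound, this gives the first two.

Lastly, Theorem \ref{wells} at $\beta=\infty$ shows that some minimizer fails to be a $\delta$-well with probability at most $\pp(\mn(0)>N)+CNe^{-c\sqrt N}$. This tends to zero.

\subsection{Proof of Corollary \ref{slow}}
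Let $r=\lfloor N^{1/4}\rfloor$. By Lemma \ref{many} and Theorem \ref{wells}, with probability tending to one we have $\mn(r)\ge2$, and the configurations that are not $\delta$-wells have total mass at most $e^{-c\sqrt N}$. On this event there are at least two $\delta$-wells. Indeed, a unique well would have mass at least $1/2$. The two lowest configurations would then both have mass at least $e^{-\beta r}/2$, so both would be wells.

Choose $\delta'\le\delta/2$ such that $\binom Nk\le e^{\beta\delta\sqrt{kN}/2}$ for $k\le2\delta'N$. For a $\delta$-well $\sigma$, the shell $\mathcal S=\{\tau:\delta'N<d(\sigma,\tau)\le2\delta'N\}$ satisfies
\[
G(\mathcal S)/G(\sigma)\le Ne^{-\beta\delta\sqrt{\delta'}N/2}.
\]
By stationarity, this ratio bounds the probability that the chain started at $\sigma$ is in $\mathcal S$ at any given time. A chain with steps of length at most $\delta'N$ cannot leave the ball of radius $\delta'N$ around $\sigma$ without visiting $\mathcal S$. So for small $c$, it stays in that ball for $e^{cN}$ steps with probability $1-o(1)$. The balls around two distinct wells are disjoint, so the chain has not mixed by that time.

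\subsection{Proof of Corollary \ref{binary}}
We use Lindeberg's replacement method, whose role in spin glass universality is well known (see \cite{ch06}). Fix a finite $\beta$ and $\varepsilon\in(0,1)$. Replace the indicator in the definition of $H$ by a smooth function with values in $[0,1]$ that agrees with it outside $[\kappa-\varepsilon,\kappa+\varepsilon]$. This changes $\log Z$ by at most $\beta\max_\sigma Y(\sigma)$, where $Y(\sigma)$ counts the local fields in that interval.

For either law of the patterns and large $N$, $Y(\sigma)$ is binomial with success probability at most $\varepsilon$. Hence $\ee\,\varepsilon^{-Y(\sigma)}\le e^M$, and
\[
\ee\max_\sigma Y(\sigma)\le\frac{N\log2+M}{\log(1/\varepsilon)} .
\]
In the smoothed model, the third derivative of $\log Z$ in any $g_{ai}$ is $O(N^{-3/2})$. Exchanging the $MN$ entries one at a time therefore changes $\ee\log Z$ by $O(\sqrt N)$.

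Since $\varepsilon$ is arbitrary, the two values of $\ee\log Z(\beta)$ differ by $o(N)$ for every finite $\beta$. Because $|H^*+\beta^{-1}\log Z(\beta)|\le\beta^{-1}N\log2$, the same is true of $\ee H^*$, and hence of $\ee\Lambda(\beta)$. The corollary now follows from \eqref{bfdef}, \eqref{ent} and $S(\infty)\le\Lambda(\beta)$.

\subsection{Proof of Lemma \ref{steinlmm}}
Let $\bar v=\int v\,d\gamma$, and define $f$ by
\[
f(x)\phi(x)=\int_s^x(\bar v-v(y))\phi(y)\,dy .
\]
Then $f(s)=0$ and $f$ solves the equation almost everywhere. The integrand has total integral zero, so $f\phi$ has the same limit $L=\int_s^\infty(\bar v-v)\,d\gamma$ at both ends of the line. By admissibility, the average of $v$ over $[s,\infty)$ is at most $\bar v$, so $L\ge0$.

On each of the two half-lines, $\bar v-v$ is nonincreasing. So there $f\phi$ first increases and then decreases, where either part may be absent. It is therefore at least the smaller of its two endpoint values, which are $0$ and $L$. Hence $f\ge0$.

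\end{document}
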